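\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\bk}{\mathbf k}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Rough conformally compact manifolds]{The absolutely continuous spectrum on rough conformally compact manifolds}
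\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $\Delta+V$ on a conformally compact manifold whose compactified metric and potential are only bounded and measurable. Suppose that, at each point of a boundary set of positive measure, they differ from constants by terms that are square integrable over nontangential cones. We prove that the absolutely continuous spectrum then contains an explicit half-line, with infinite multiplicity. In particular, the analogue of Simon's $\cL^2$ conjecture holds for bounded potentials on hyperbolic space of every dimension, and Mazzeo's half-line remains the absolutely continuous spectrum for square-Dini compactifications with variable curvature at infinity. The exponent $2$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Conformally compact manifolds generalize the Poincar\'e ball. They arose in general relativity and have become a basic tool in conformal geometry. Much of their appeal for analysis is that a wave can leave every compact set and be recorded on the boundary. The part of the spectrum that describes such waves is the absolutely continuous spectrum. In this article we ask how much of the structure at the boundary it actually needs.

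Let $\overline M$ be a compact connected smooth manifold of dimension $n+1\ge2$, with interior $M$ and nonempty boundary $Y$. Let $\rho$ be a smooth boundary defining function. We consider metrics
\[ g=\rho^{-2}\,\overline g \]
on $M$. If $\overline g$ is a smooth metric on $\overline M$, then $(M,g)$ is \emph{conformally compact}. Its sectional curvatures tend to $-\alpha(\xi)^2$ at $\xi\in Y$, where $\alpha=|d\rho|_{\overline g}$, and we write $\alpha_0=\min_Y\alpha$. If $\overline g$ is only measurable, and lies between two positive multiples of a smooth metric on $\overline M$, we call $(M,g)$ a \emph{rough conformally compact manifold}. For a bounded real function $V$, the form $\int(|du|_g^2+V|u|^2)\,d\Vol_g$ on the Sobolev space $\cH^1(M)$ defines a self-adjoint operator $H=\Delta+V$ on $\cL^2(M)$.

In the smooth case Mazzeo \cite{M1,M2} showed that the essential spectrum of $\Delta$ is $[n^2\alpha_0^2/4,\infty)$ and has no eigenvalues in its interior. The resolvent on this half-line was constructed by Mazzeo and Melrose \cite{MM} for constant $\alpha$, and by Borthwick \cite{Bo}, at generic energies, for variable $\alpha$. Charalambous and Rowlett \cite{CR} proved that each limiting curvature $-\alpha(\xi)^2$ contributes a parabolic region to the $\cL^p$ spectrum. For $p=2$ this region is the ray $[n^2\alpha(\xi)^2/4,\infty)$. Their approximate eigenfunctions live near one boundary point and do not see the rest of the manifold. This suggests that absolute continuity might also be produced by a small part of the boundary. Approximate eigenfunctions, however, cannot detect the spectral type.

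Smoothness at the boundary means that the geometry approaches its limit exponentially fast in the distance $r$ from a base point. Commutator methods reach rates of about $1/r$, and slower rates under additional hypotheses on derivatives; see Kumura \cite{Ku} and Ito and Skibsted \cite{IS}. Certain special Hadamard manifolds are treated in \cite{BMP}. These methods also exclude singular spectrum, so they cannot go much further. Indeed, Jitomirskaya and Liu \cite{JL} obtained dense embedded eigenvalues when the curvature converges only slightly more slowly than $1/r$.

On the half-line the situation beyond this rate is understood. After work of Christ and Kiselev \cite{CK} and Remling \cite{Re}, Deift and Killip \cite{DK} proved that a square integrable potential preserves the absolutely continuous spectrum. Simon \cite{Si} conjectured that the same is true on $\R^d$ when $\int V^2(1+|x|)^{1-d}dx<\infty$. This is known as the $\cL^2$ conjecture. It has been verified under additional assumptions on the oscillation or the angular derivatives of $V$; see for example \cite{D1,LNS,Pe}. The work closest to ours is that of Denisov \cite{D2}, who proved the analogous statement on a regular tree; see also \cite{DKi}. His proof rests on the exact factorization of the Green function along a path, which has no counterpart on a manifold. To our knowledge, the corresponding statement was not known on the hyperbolic plane, even for $|V|\le C(1+r)^{-3/4}$.

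Our hypothesis is imposed at one boundary point at a time. In coordinates $(x,y)$ near $\xi\in Y$, with $x=\rho$, a \emph{cone} at $\xi$ is a set $\{|y-\xi|<\beta x,\ x<x_0\}$ with $\beta>0$ and $x_0$ small.

\begin{Def}\label{def:reg}
A point $\xi\in Y$ is \emph{regular} if there are a positive definite matrix $\overline g(\xi)$ and a real number $V(\xi)$ such that
\[ \int_{\mathcal C}\Big(|\overline g-\overline g(\xi)|^2+|V-V(\xi)|^2\Big)\,d\Vol_g<\infty \]
for every cone $\mathcal C$ at $\xi$. At such a point we set
\[ \alpha(\xi)=|d\rho|_{\overline g(\xi)},\qquad \tau(\xi)=\frac{n^2\alpha(\xi)^2}{4}+V(\xi). \]
\end{Def}

Regularity and $\tau$ do not depend on the coordinates. The values $\overline g(\xi)$ and $V(\xi)$ are limits of averages of $\overline g$ and $V$, so they are measurable in $\xi$.

\begin{thm}\label{th1}
Let $(M,g)$ be a rough conformally compact manifold, and let $V$ be bounded and real. Assume that the regular points form a set of positive measure in $Y$, and let $\tau_0$ be the essential infimum of $\tau$ on this set. Then the absolutely continuous spectrum of $H$ contains $[\tau_0,\infty)$, and its multiplicity is infinite almost everywhere on this half-line.

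More precisely, for every compact interval $I\subset(\tau_0,\infty)$ and every $N\ge1$ there are $f_1,\dots,f_N\in C_c^\infty(M)$ whose $N\times N$ matrix of spectral measures $\Sigma$ satisfies
\begin{equation}\label{eq:szego}
\int_I\log\det\Sigma'(\lambda)\,d\lambda>-\infty .
\end{equation}
Here $\Sigma'$ is the density of the absolutely continuous part of $\Sigma$.
\end{thm}

No derivative of the metric is controlled, the limiting curvature may be discontinuous, and the regular points may be nowhere dense. The first consequence is the $\cL^2$ conjecture in this geometry.

\begin{cor}\label{cor1}
Let $(M,g)$ be conformally compact, and let $V$ be bounded and real with $\int_MV^2\rho^n\,d\Vol_g<\infty$. Then the conclusions of Theorem \ref{th1} hold with $\tau_0=n^2\alpha_0^2/4$. In particular, they hold on hyperbolic space, with $\tau_0=n^2/4$, whenever $V$ is bounded and, in polar coordinates,
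\[ \int_{S^n}\int_0^\infty V(r,\theta)^2\,dr\,d\theta<\infty . \]
\end{cor}

The second concerns the regularity of the compactification.

\begin{cor}\label{cor2}
Suppose that $\overline g$ is a continuous metric on $\overline M$, and that $|\overline g(w)-\overline g(\xi)|\le\varpi(|w-\xi|)$ in boundary charts for $\xi\in Y$. Assume that $\varpi$ is nondecreasing and $\int_0^1\varpi(x)^2\,dx/x<\infty$. Then the absolutely continuous spectrum and the essential spectrum of $\Delta$ are both equal to $[n^2\alpha_0^2/4,\infty)$.
\end{cor}

On surfaces the hypothesis can be expressed through the curvature alone.

\begin{cor}\label{cor3}
Let $M$ be a smooth, complete, simply connected surface whose curvature $\kappa$ lies between two negative constants, and let $G_o$ be its Green function with pole $o$. If $\int_M(\kappa+1)^2G_o\,d\Vol<\infty$, then the conclusions of Theorem \ref{th1} hold for $\Delta$ with $\tau_0=1/4$. This is the case if $|\kappa+1|\le v(r)$ with $v\in\cL^2(0,\infty)$.
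\end{cor}

Known one-dimensional examples show that the exponents in all three corollaries are sharp.

\begin{prop}\label{prop:sharp}
In every dimension there is a potential $V=O(r^{-1/2})$ on hyperbolic space such that $\Delta+V$ has no absolutely continuous spectrum. There is also a smooth metric of pinched negative curvature on the open ball whose Laplacian has no absolutely continuous spectrum, whose curvatures are $-1+O(r^{-1/2})$, and which has a continuous compactification with $\varpi(x)=O(|\log x|^{-1/2})$.
\end{prop}

\subsection{Organization and outline}
In \S\ref{s:local} we follow a solution at a nonreal energy $\lambda$ into one boundary point. We pass from each half-ball about this point to a smaller one by a transfer operator with a single dominant direction. This replaces the factorization available on a tree. The resulting asymptotic formula is of Hartman--Wintner type \cite{HW}; formulas of this kind for elliptic boundary problems are due to Kozlov and Maz'ya \cite{KM}. What we need, and prove, is a version in which the perturbation may be large away from a cone and the error in the exponent is only polynomial in $1/\Ima\lambda$. In \S\ref{s:average} we average over the boundary point, using the sawtooth regions and square functions of the Calder\'on--Stein theory \cite{St}. Related quadratic conditions govern the stability of harmonic measure \cite{FKP}. In \S\ref{s:ac} we reach the real axis by subharmonicity in a flat triangle, a device used by Killip \cite{Ki} and Denisov \cite{D1}, and we prove Theorem \ref{th1}. The corollaries and Proposition \ref{prop:sharp} are proved in \S\ref{s:cor}, and \S\ref{s:conclude} contains some final remarks.

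\section{Solutions near a boundary point}\label{s:local}

Fix $I$ as in Theorem \ref{th1} and a compact interval $J\subset(\tau_0,\infty)$ whose interior contains $I$. The regular points with $\tau<\min J$ have positive measure. We work in a boundary chart $w=(x,y)$ that contains the half-ball $|w|\le4$, with $x$ a constant multiple of $\rho$. From now on $\overline g$ is the matrix of $x^2g$, so that $\alpha=|dx|_{\overline g}$, and we identify $\xi\in\R^n$ with $(0,\xi)$.

We regard $\alpha$ and $\tau$ as smooth functions of the pair $p=(\overline g(\xi),V(\xi))$. By a countable covering argument we can choose the chart, and a closed ball $\cP$ of such pairs on which $\tau<\min J$, so that
\[ E_1=\{\xi \text{ regular}:\ |\xi|<1,\ p(\xi)\in\cP\} \]
has positive measure. For $|w|>4$ we redefine $\overline g$ to be the identity and $V$ to be zero. The coefficients are then defined on the whole half-space $\Hy=\{x>0\}$.

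We use the following conventions.
\begin{enumerate}
\item The energy $\lambda$ satisfies $\Rea\lambda\in J$ and $0<\eta:=\Ima\lambda\le1$.
\item The letters $C,c$ denote positive constants that are independent of $\lambda$, of $\xi\in E_1$, and of the integers $j,l,R$ below.
\item The letter $K$ denotes a quantity $C\eta^{-C}$, which may change from line to line.
\end{enumerate}

\subsection{The model operator}
Let $D=x\nabla$, $d\mu=x^{-n-1}dx\,dy$, and $|u|_1=|u|+|Du|$. Let $\cH^1$ be the space of functions on $\Hy$ with $|u|_1\in\cL^2(\mu)$, in which $C_c^\infty(\Hy)$ is dense. Its dual is $\cH^{-1}$, and the pairing is bilinear. The operator $H-\lambda$ corresponds to $P:\cH^1\to\cH^{-1}$,
\[ \langle Pu,v\rangle=\int_\Hy\big(a\,Du\cdot Dv+(q-\lambda m)uv\big)\,d\mu, \]
where $m=\sqrt{\det\overline g}$, $a=m\overline g^{-1}$, and $q=mV$. Put $\bc=(a,m,q)$.

For the rest of this section fix $\xi\in E_1$. Let $\bb(\xi)$ be the value of $\bc$ computed from $p(\xi)$, and let $P_0$ be the operator with these constant coefficients. With $W=P-P_0$ and $\delta=\delta_\xi=|\bc-\bb(\xi)|\le C$, we have
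\begin{equation}\label{eq:basic}
|\langle Wu,v\rangle|\le C\int\delta\,|u|_1|v|_1\,d\mu,\qquad \|P^{-1}\|+\|P_0^{-1}\|\le C/\eta .
\end{equation}
The second bound follows from the Lax--Milgram lemma, because the real and imaginary parts of $\langle Pu,\overline u\rangle$ give $|\langle Pu,\overline u\rangle|\ge c\eta\|u\|_{\cH^1}^2$.

Set $|w|_\xi=\alpha\,|w-\xi|_{\overline g(\xi)}$. A linear change of the variables $w-\xi$ that keeps $x$ turns this into the Euclidean norm. Hence $\alpha^2x^{-2}\overline g(\xi)$ is a hyperbolic metric of curvature $-1$, and we denote its distance by $d$. Define
\[ t=-\log|w|_\xi,\qquad \omega=\frac{x}{|w|_\xi}\le1,\qquad s=\frac n2-\frac i\alpha\sqrt{\lambda-\tau},\qquad \sigma=\Rea s, \]
with the principal square root. Then $\alpha^2s(n-s)=\lambda-V(\xi)$. There is $c_0\in(0,1]$ such that, uniformly on $\cP$,
\begin{equation}\label{eq:sigma}
c_0\eta\le\sigma-n/2\le C\eta .
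\end{equation}
Dilations about $\xi$ preserve $D$, $\mu$, $P_0$ and $\omega$, and they translate $t$. We have $|Dt|+|D^2t|\le C\omega$. The slabs $S_j=\{j\le t\le j+1\}$ satisfy
\begin{equation}\label{eq:slab}
\int_{S_j}\omega^{2\sigma}d\mu\le C/\eta .
\end{equation}
The equation $P_0u=0$ has the solutions
\[ e_-=x^s=e^{-st}\omega^s,\qquad e_+=x^s|w|_\xi^{-2s}=e^{st}\omega^s, \]
and $|De_\pm|\le C|e_\pm|$.

By the classical formula for the hyperbolic resolvent (see \cite{GZ}), we have $P_0^{-1}f(w)=\langle f,G(w,\cdot)\rangle$, where
\[ G=\gamma\,(2\cosh d)^{-s}\,{}_2F_1\big(\tfrac s2,\tfrac{s+1}2;s-\tfrac n2+1;\cosh^{-2}d\big),\qquad \gamma=\frac{\alpha^{n-1}\,\Gamma(s)}{2\pi^{n/2}\,\Gamma(s-\frac n2+1)} . \]
In particular $|G|+|D_wG|\le Ce^{-\sigma d}$ for $d\ge1$. In the new linear coordinates $2\cosh d(w,w')=(|w|^2+|w'|^2-2y\cdot y')/(xx')$. Therefore
\begin{equation}\label{eq:factor}
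G(w,w')=\gamma\,e_-(w)\,e_+(w')\big(1+O(e^{t(w')-t(w)})\big)\quad\text{for } t(w)\ge t(w')+2 .
\end{equation}
The remainder obeys the same bound after $D_w$, $D_{w'}$, or both are applied.

We measure the perturbation at level $j$ by
\[ \eps_j^2=\int_\Hy\delta^2e^{-2\sigma|t-j|}\omega^{2\sigma}d\mu . \]
By \eqref{eq:sigma} and \eqref{eq:slab}, $\eps_j\le K$ and
\begin{equation}\label{eq:G}
\sum_{j\ge0}\eps_j^2\le K+C\,\cG(\xi,\eta),\qquad \cG(\xi,\eta):=\int_{x<1}\delta_\xi^2\Big(\frac{x}{|w-\xi|}\Big)^{n+c_0\eta}d\mu .
\end{equation}

\subsection{Transfer operators}
Let $\chi_j=\chi(t-j)$, where $\chi$ is a smooth nondecreasing function equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\cH_j$ consist of the elements of $\cH^{-1}$ supported in $S_j$. For $f\in\cH_j$ put
\[ A(f)=\gamma\langle f,e_+\rangle,\qquad\text{and let}\quad f_j^0=P_0(\chi_je_-)\in\cH_j . \]
The pairing is defined by multiplying $e_+$ by a cutoff in $t$ that equals $1$ near $S_j$. By \eqref{eq:slab},
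\begin{equation}\label{eq:Abound}
|A(f)|\le Ke^{\sigma j}\|f\|,\qquad \|f_j^0\|\le Ke^{-\sigma j}.
\end{equation}
By \eqref{eq:slab} and \eqref{eq:factor}, for $l\ge4$,
\[ \|P_0^{-1}f-A(f)e_-\|_{\cH^1(S_{j+l})}\le C\eta^{-1}e^{-(\sigma+1)l}\|f\| . \]
Taking $f=f_j^0$ and letting $l\to\infty$ shows that $A(f_j^0)=1$. The same estimate allows us to fix an integer $L$, with $4\le L\le C\log(2/\eta)$, such that the operators
\[ \cT_j=[P,\chi_{j+L}]P^{-1},\qquad \cT_j^0=[P_0,\chi_{j+L}]P_0^{-1} \]
from $\cH_j$ to $\cH_{j+L}$ satisfy
\begin{equation}\label{eq:contract}
e^{\sigma L}\|\cT_j^0f\|\le\tfrac14\|f\|\quad\text{whenever } A(f)=0 .
\end{equation}
Factors $e^{CL}$ can be absorbed in $K$. Since $\chi_{j+L}f=0$ for $f\in\cH_j$, we have
\begin{equation}\label{eq:cocycle}
P^{-1}\cT_jf=\chi_{j+L}P^{-1}f .
\end{equation}
Thus $f$ and $\cT_jf$ generate the same solution near $\xi$.

The operator $W$ need not be small when $\eps_j$ is. The next lemma holds because the commutators carry a factor $\omega$, which is small far from the cone.

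\begin{lem}\label{le:small}
There is a constant $\vartheta\in(0,1]$ such that $\|\cT_j-\cT_j^0\|\le K\eps_j^\vartheta$.
\end{lem}

\begin{proof}
We have
\[ \cT_j-\cT_j^0=\big([W,\chi_{j+L}]-[P_0,\chi_{j+L}]P_0^{-1}W\big)P^{-1}. \]
Put $\eps=\eps_{j+L}\le K\eps_j$, and dilate so that level $j+L$ becomes level $0$. After taking a transpose, it suffices to bound $[W,\chi_0]$ and $WP_0^{-1}[P_0,\chi_0]$, as maps $\cH^1\to\cH^{-1}$, by $K\eps^\vartheta$. We may assume $0<\eps<1$.

Let $o$ be the point where $t=0$ and $\omega=1$. Since $\cosh d(w,o)=\omega^{-1}\cosh t$, the quantity $\eps^2$ is comparable to $\int\delta^2e^{-2\sigma d(w,o)}d\mu$. For $0<h<1$ let $Z=S_0\cap\{\omega\ge h\}$. Then $\mu(Z)\le Ch^{-n}$, and the unit neighborhood of $Z$ lies in a ball $Z'$ about $o$ of radius $\log(1/h)+C$. Hence $\|\delta\|_{\cL^2(Z')}\le Ch^{-\sigma}\eps$. The function $\delta$ is bounded, and $\cH^1$ embeds in a Lebesgue space with exponent greater than $2$. H\"older's inequality therefore gives $\vartheta_0=\vartheta_0(n)>0$ such that
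\begin{equation}\label{eq:sob}
\|\delta v\|_{\cL^2(Z')}\le C(h^{-\sigma}\eps)^{\vartheta_0}\|v\|_{\cH^1}.
\end{equation}
Now
\[ |\langle[W,\chi_0]u,v\rangle|\le C\int_{S_0}\delta\,\omega\,\big(|u||Dv|+|Du||v|\big)\,d\mu . \]
Splitting $S_0$ into $Z$ and its complement gives $\|[W,\chi_0]\|\le Ch+C(h^{-\sigma}\eps)^{\vartheta_0}$.

Next let $\|v\|_{\cH^1}=1$. Then $\phi=[P_0,\chi_0]v$ is a function supported in $S_0$, and $|\phi|\le C\omega|v|_1$. By \eqref{eq:basic}, its part outside $Z$ contributes at most $Kh$ to $\|WP_0^{-1}\phi\|$. Let $U=P_0^{-1}(1_Z\phi)$. By elliptic regularity on hyperbolic space, $U$ and $DU$ have norm at most $K$ in $\cH^1$, so \eqref{eq:sob} applies to them. Outside $Z'$ the bound on $G$ gives $|U|_1\le Ch^{-\sigma-n/2}e^{-\sigma d(w,o)}$. Consequently
\[ \|WP_0^{-1}\phi\|\le K\big(h+(h^{-\sigma}\eps)^{\vartheta_0}+h^{-\sigma-n/2}\eps\big). \]
Since $\sigma\le C$, the lemma follows by taking $h$ to be a small fixed power of $\eps$.
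\end{proof}

The part of the perturbation that is linear in $W$ is recorded by
\begin{equation}\label{eq:Psi}
\Psi_R=\Psi_R(\xi,\lambda)=-\gamma\big\langle W\big((\chi_0-\chi_R)e_-\big),e_+\big\rangle .
\end{equation}
By \eqref{eq:basic} and \eqref{eq:slab}, $|\Psi_{j+1}-\Psi_j|\le K\eps_j\le K$. The increment $\ell_j=\Psi_{j+L}-\Psi_j$ also satisfies $|\ell_j|\le K\eps_j$.

\begin{lem}\label{le:rec}
For $f\in\cH_j$ let $A=A(f)$ and $B=e^{\sigma j}\|f-Af_j^0\|$. Let $A'$ and $B'$ be the same quantities for $\cT_jf$ at level $j+L$. Then
\begin{align}
\|P^{-1}f-A\chi_je_-\|_{\cH^1}&\le Ke^{-\sigma j}\big(\eps_j|A|+B\big),\label{eq:r0}\\
|A'-(1+\ell_j)A|&\le K\eps_j^2|A|+K\eps_jB,\label{eq:r1}\\
B'&\le K\eps_j|A|+\big(\tfrac14+K\eps_j^\vartheta\big)B.\label{eq:r2}
\end{align}
\end{lem}

\begin{proof}
We have $P^{-1}f_j^0=\chi_je_--P^{-1}W(\chi_je_-)$ and $\|W(\chi_je_-)\|\le Ce^{-\sigma j}\eps_j$. This proves \eqref{eq:r0}.

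Put $v=(1-\chi_{j+L})P^{-1}f$, so that $f-\cT_jf=Pv$ by \eqref{eq:cocycle}. The function $e_+$ has finite $\cH^1$ norm on $\{t\le j+L+2\}$ and solves $P_0e_+=0$. Hence $\langle P_0v,e_+\rangle=0$, and
\begin{equation}\label{eq:wronsk}
A'=A-\gamma\langle Wv,e_+\rangle .
\end{equation}
By \eqref{eq:r0}, $v$ equals $A(\chi_j-\chi_{j+L})e_-$ up to an error that is supported in $\{t\le j+L+1\}$ and has norm at most $Ke^{-\sigma j}(\eps_j|A|+B)$. On this set the $\cL^2$ norm of $\delta|e_+|_1$ is at most $Ke^{\sigma j}\eps_j$. This proves \eqref{eq:r1}.

Finally,
\[ \cT_jf_j^0-f^0_{j+L}=[W,\chi_{j+L}]e_--[P,\chi_{j+L}]P^{-1}W(\chi_je_-) \]
has norm at most $Ke^{-\sigma j}\eps_j$. Write $f=Af_j^0+f'$. By Lemma \ref{le:small},
\[ \cT_jf=Af^0_{j+L}+\cT_j^0f'+f'',\qquad e^{\sigma(j+L)}\|f''\|\le K\big(\eps_j|A|+\eps_j^\vartheta B\big). \]
The identity \eqref{eq:wronsk} with $W=0$ gives $A(\cT_j^0f')=A(f')=0$. Therefore
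\[ \cT_jf-A'f^0_{j+L}=\cT_j^0f'+f''-A(f'')f^0_{j+L}, \]
and \eqref{eq:r2} follows from \eqref{eq:Abound} and \eqref{eq:contract}.
\end{proof}

\subsection{The asymptotic formula}
Let $\cN_j$ be the space of $u\in\cH^1$ that solve $Pu=0$ in $\{t>j\}$. We observe these solutions on the boxes
\[ \cB_R(\xi)=\{e^{-R-1}<x<e^{-R},\ |y-\xi|<e^{-R}\}. \]
All the boxes have the same $\mu$-measure, and $|t-R|\le C$ on $\cB_R(\xi)$.

\begin{prop}\label{prop:ray}
\textup{(a)} For all integers $j,R\ge0$ and all $u\in\cN_j$,
\[ \|u\|_{\cL^2(\cB_R(\xi))}\le\|u\|_{\cH^1}\exp\Big(\Rea(\Psi_R-sR)+K\big(1+j+\cG(\xi,\eta)\big)\Big). \]
\textup{(b)} Fix $\lambda$ and assume $\cG(\xi,\eta)<\infty$. For every $u\in\cN_j$ there is a number $\cA_\xi(u)$ such that
\[ \big\|e^{-\Psi_R}x^{-s}u-\cA_\xi(u)\big\|_{\cL^2(\cB_R(\xi))}\longrightarrow0\quad\text{as }R\to\infty . \]
The functional $\cA_\xi$ is linear and continuous on $\cN_j$, and it is nonzero for large $j$.
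\end{prop}

\begin{proof}
We first show that, in the notation of Lemma \ref{le:rec},
\begin{equation}\label{eq:lyap}
|A'|^2+B'^2\le\exp\big(2\Rea\ell_j+K\eps_j^2\big)\,\big(|A|^2+B^2\big).
\end{equation}
Let $K_0\ge1$ be a value of $K$ that is valid in that lemma and in the bound for $\ell_j$. If $K_0\eps_j^\vartheta\le1/12$, then $|\ell_j|\le K_0\eps_j\le1/12$, and the Cauchy--Schwarz inequality gives
\begin{align*}
|A'|^2&\le\big((|1+\ell_j|+K_0\eps_j^2)^2+4K_0^2\eps_j^2\big)\big(|A|^2+\tfrac14B^2\big),\\
B'^2&\le2K_0^2\eps_j^2|A|^2+\tfrac29B^2 .
\end{align*}
With $\Lambda=1+2\Rea\ell_j+CK_0^2\eps_j^2\ge1/2$, the sum is at most $\Lambda|A|^2+(\Lambda/4+2/9)B^2\le\Lambda(|A|^2+B^2)$. If instead $K_0\eps_j^\vartheta>1/12$, then $\eps_j^2\ge1/K$. In that case \eqref{eq:lyap} follows, with a larger $K$, from the crude bounds $|A'|^2+B'^2\le K(|A|^2+B^2)$ and $|\ell_j|\le K$.

Now let $f\in\cH_{j_0}$ with $j_0\ge0$, and let $u=P^{-1}f$. Apply the transfer operators to $f$ successively. This produces numbers $A_i,B_i$ for $i=j_0,j_0+L,\dots$, which we normalize by
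\[ \tilde A_i=e^{\Psi_{j_0}-\Psi_i}A_i,\qquad \tilde B_i=|e^{\Psi_{j_0}-\Psi_i}|\,B_i . \]
By \eqref{eq:lyap},
\begin{equation}\label{eq:iter}
|\tilde A_i|^2+\tilde B_i^2\le\big(|A_{j_0}|^2+B_{j_0}^2\big)\exp\Big(K\sum_{l\ge j_0}\eps_l^2\Big).
\end{equation}
By \eqref{eq:cocycle} and \eqref{eq:r0},
\begin{equation}\label{eq:approx}
\|u-A_ie_-\|_{\cL^2(t\ge i+1)}\le Ke^{-\sigma i}\big(\eps_i|A_i|+B_i\big).
\end{equation}
For $u\in\cN_j$ we apply this to $\chi_{j+1}u$, with $j_0=j+1$ and $f=[P,\chi_{j+1}]u$. If $R\le j+C$, then (a) is trivial because $|\Psi_R|\le KR$. Otherwise take the largest index $i$ with $\cB_R(\xi)\subset\{t\ge i+1\}$. Then $|R-i|\le L+C$, and (a) follows from \eqref{eq:G}, \eqref{eq:Abound}, \eqref{eq:iter} and \eqref{eq:approx}.

In (b) the energy is fixed, so $K$ is a constant and $(\eps_i)$ is square summable. For large $i$, Lemma \ref{le:rec} gives
\[ \tilde B_{i+L}\le\tfrac12\tilde B_i+K\eps_i|\tilde A_i|,\qquad |\tilde A_{i+L}-\tilde A_i|\le K\eps_i^2|\tilde A_i|+K\eps_i\tilde B_i . \]
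The sequence $(\tilde A_i)$ is bounded by \eqref{eq:iter}. The first inequality shows that $(\tilde B_i)$ is square summable, and the second then shows that $\tilde A_i$ converges. Moreover $\Psi_R-\Psi_i\to0$ when $R-i$ stays bounded. Thus \eqref{eq:approx} yields the asserted limit, with $\cA_\xi(u)=e^{-\Psi_{j_0}}\lim\tilde A_i$. It is linear in $u$, and it is continuous by (a).

Finally, take $f=f_{j_0}^0$ with $j_0$ large, so that $A_{j_0}=1$ and $B_{j_0}=0$. The same inequalities give $\sum\tilde B_i^2\le K\sum_{l\ge j_0}\eps_l^2$, and hence $|\lim\tilde A_i-1|\le K\sum_{l\ge j_0}\eps_l^2<1$. So $\cA_\xi$ does not vanish at $P^{-1}f^0_{j_0}\in\cN_{j_0+1}$.
\end{proof}

\section{Averaging over the boundary}\label{s:average}

Proposition \ref{prop:ray} leaves two quantities to be controlled, the quadratic term $\cG$ and the linear term $\Psi_R$. We do this in the mean over a suitable subset of $E_1$. Write
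\[ \zeta_\xi(w)=\big(x/|w-\xi|\big)^{n+c_0\eta}. \]

\begin{lem}\label{le:saw}
There is a compact set $E\subset E_1$ of positive measure, independent of $\lambda$, with the following properties. Let $\Omega=\{\operatorname{dist}(y,E)<x<1\}$ and $\Omega'=\{x<1\}\setminus\Omega$.
\begin{enumerate}
\item There is a bounded, compactly supported function $\bb^*(y)$ such that $\bd=(\bc-\bb^*)1_\Omega$ belongs to $\cL^2(dx\,dy/x)$.
\item $\int_E\int_{\Omega'}\zeta_\xi\,d\mu\,d\xi\le K$.
\item $\int_E\cG(\xi,\eta)\,d\xi\le K$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\xi\in E_1$ put
\[ \beta_\xi(x)^2=x^{-n}\int_{|y-\xi|<3x}|\bc(x,y)-\bb(\xi)|^2dy . \]
By Definition \ref{def:reg}, $\int_0^1\beta_\xi^2\,dx/x$ is finite. Choose $E_0\subset E_1$ of positive measure on which this integral is bounded. By the Lebesgue density theorem there is a compact set $E\subset E_0$ of positive measure such that
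\[ |\{\xi'\in E_0:|\xi'-\xi|<x\}|\ge cx^n\quad\text{for }\xi\in E,\ 0<x<1 . \]
Let $y^*\in E$ be a nearest point to $y$, chosen in a Borel way. Set $\bb^*(y)=\bb(y^*)$ for $|y|<2$, and $\bb^*(y)=0$ otherwise.

(1) Let $\overline\bc(x,y)$ be the mean of $\bc(x,\cdot)$ over the ball of radius $x$ about $y$. Then
\begin{equation}\label{eq:mean}
|\overline\bc(x,y)-\bb(\xi)|\le C\beta_\xi(x)\quad\text{for }|y-\xi|<2x .
\end{equation}
It follows that $\int_{|y-\xi|<2x<2}|\bc-\overline\bc|^2d\mu\le C$ for $\xi\in E_0$. Integrate this over $E_0$. A point $(x,y)\in\Omega$ is counted for a set of $\xi$ of measure at least $cx^n$, so $\iint_\Omega|\bc-\overline\bc|^2dx\,dy/x\le C$. On $\Omega$ we also have $|\overline\bc(x,y)-\bb^*(y)|\le C\beta_{y^*}(x)$ by \eqref{eq:mean}. This proves (1).

(2) Let $\theta=c_0\eta$ and $\varrho=\operatorname{dist}(y,E)$. On $\Omega'$ we have $0<x\le\varrho$. Each $y$ with $|y|<2$ contributes at most
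\[ \int_0^\varrho x^{\theta-1}dx\int_{|\xi-y|\ge\varrho}|\xi-y|^{-n-\theta}d\xi\le C\theta^{-2}. \]
The region $|y|\ge2$ contributes at most $C\theta^{-1}\int_{|y|\ge2}|y|^{-n-\theta}dy\le C\theta^{-2}$.

(3) The contribution of $\Omega'$ is bounded by (2). On $\Omega$ we use $\delta_\xi\le|\bd|+|\bb^*(y)-\bb(\xi)|$. Since $\int\zeta_\xi(w)\,d\xi\le Kx^n$, the first term contributes at most $K$ by (1). Since $\int_0^1\zeta_\xi\,x^{-n-1}dx\le K|y-\xi|^{-n}$, it remains to show that
\begin{equation}\label{eq:log}
\int_E\int_{|y|<2}\frac{|\bb^*(y)-\bb(\xi)|^2}{|y-\xi|^n}\,dy\,d\xi<\infty .
\end{equation}
If $\xi\in E$ and $|y-\xi|<x<1$, then $|y-y^*|<x$, and \eqref{eq:mean} gives
\[ |\bb^*(y)-\bb(\xi)|^2\le C\beta_{y^*}(x)^2+C\beta_\xi(x)^2 . \]
Integrate against $x^{-n-1}dx\,dy\,d\xi$ over this range. The right side has a finite integral. On the left, $\int_{|y-\xi|}^1x^{-n-1}dx\ge c|y-\xi|^{-n}$ for $|y-\xi|<1/2$. This proves \eqref{eq:log}.
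\end{proof}

We have no bound for $\Psi_R$ that is uniform in $R$. The next result shows that its divergent part is a pure phase at real energies.

\begin{prop}\label{prop:phase}
There are functions $\Theta_R(\xi,\lambda)$, measurable in $\xi\in E$ and holomorphic in $\lambda$, such that for all integers $R\ge0$
\[ |\Rea\Theta_R(\xi,\lambda)|\le C\eta R,\qquad \int_E|\Psi_R(\xi,\lambda)-\Theta_R(\xi,\lambda)|\,d\xi\le K . \]
\end{prop}

\begin{proof}
For a constant vector $\dot\bc=(\dot a,\dot m,\dot q)$, the expression
\[ -\gamma\big(\dot a\,De_-\cdot De_++(\dot q-\lambda\dot m)e_-e_+\big) \]
is invariant under dilations about $\xi$. We may therefore write it as $\bk(p,z)\cdot\dot\bc$, where $z=(y-\xi)/x$ and the dependence on $\lambda$ is suppressed. The function $\bk$ is $\omega^{2s}$ times a smooth function of $(p,z)$ that is bounded together with its derivatives. Each derivative of $\omega^{2s}$ in $p$ produces at most one factor $\log(2+|z|)$. By \eqref{eq:sigma}, $\bk$ and its derivatives in $(p,z)$ up to any fixed order are thus bounded by
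\begin{equation}\label{eq:kernel}
K(1+|z|)^{-n-c_0\eta}.
\end{equation}

In \eqref{eq:Psi} the slabs $S_0$ and $S_R$ contribute $O(K)$. The remaining domain of integration can be replaced by $\{e^{-R}<x<1\}$ at the same cost. Indeed, $\{t>R\}\subset\{x<e^{-R}\}$, and since $d\mu=dz\,dx/x$, the integral of $|\bk|$ over the difference of these two sets is at most $C\int|\bk|\log(2+|z|)\,dz\le K$. The same holds for $R=0$. Hence
\begin{equation}\label{eq:Psi2}
\Psi_R=\int_{e^{-R}}^1\int_{\R^n}\bk(p(\xi),z)\cdot\big(\bc(x,\xi+xz)-\bb(\xi)\big)\,dz\,\frac{dx}x+O(K).
\end{equation}

We next compute $\overline\bk(p)=\int\bk(p,z)\,dz$. The beta integral gives
\[ \int_{\R^n}e_+\,dy=c_1(p)\,\frac{\Gamma(s-n/2)}{\Gamma(s)}\,x^{n-s},\qquad c_1(p)>0 . \]
The derivatives of $e_+$ in $y$ have integral zero, and $De_-=(sx^s,0)$. By the formula for $\gamma$,
\[ \overline\bk(p)\cdot\dot\bc=-\frac{c_2(p)}{s-n/2}\big(\dot a_{00}\,s(n-s)+\dot q-\lambda\dot m\big),\qquad c_2(p)>0, \]
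where the index $0$ refers to $x$. This expression is holomorphic in $\lambda$ across $J$. For $\lambda\in J$ the number $s-n/2$ is imaginary and $s(n-s)$ is real, so $\overline\bk$ is imaginary. Therefore $|\overline\bk|\le C$ and $|\Rea\overline\bk|\le C\eta$.

Fix a real $\phi\in C_c^\infty(\R^n)$ with integral $1$. Define $\Theta_R$ as the integral in \eqref{eq:Psi2} with $\bk$ replaced by $\overline\bk\phi$. The first assertion follows.

The kernel $\bk^0=\bk-\overline\bk\phi$ satisfies \eqref{eq:kernel} and has integral zero in $z$. So $\bb(\xi)$ drops out of $\Psi_R-\Theta_R$. On $\{x<1\}$ write $\bc=\bb^*+\bd+(\bc-\bb^*)1_{\Omega'}$. The last term contributes at most $K$ in $\cL^1(E)$, by Lemma \ref{le:saw}(2). The other two contribute $X(p(\xi),\xi)$, where
\[ X(p,\xi)=\int_{e^{-R}}^1\int_{\R^n}\bk^0(p,z)\cdot\big(\bb^*(\xi+xz)+\bd(x,\xi+xz)\big)\,dz\,\frac{dx}x . \]
By \eqref{eq:kernel} and the vanishing of the integral, the Fourier transform of $\bk^0$ in $z$ satisfies $|\widehat{\bk^0}(p,\upsilon)|\le K\min(|\upsilon|^{c_0\eta/2},|\upsilon|^{-1})$. Hence
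\[ \sup_\upsilon\int_0^\infty\Big(|\widehat{\bk^0}(p,x\upsilon)|+|\widehat{\bk^0}(p,x\upsilon)|^2\Big)\frac{dx}x\le K . \]
Plancherel's theorem, with the Cauchy--Schwarz inequality in $x$ for the term $\bd$, now gives
\[ \|X(p,\cdot)\|_{\cL^2(\R^n)}\le K\big(\|\bb^*\|_{\cL^2}+\|\bd\|_{\cL^2(dx\,dy/x)}\big)\le K . \]
The same argument applies to the derivatives of $X$ in $p$ of order at most $\dim\cP$. By the Sobolev inequality on the ball $\cP$, the function $\sup_p|X(p,\xi)|$ has norm at most $K$ in $\cL^2(\R^n)$. Since $E$ has finite measure, the proposition follows.
\end{proof}

\section{The absolutely continuous spectrum}\label{s:ac}

We now return to $M$. If $u\in\cH^1(M)$ solves $(H-\lambda)u=0$ near a point of $E$, then Proposition \ref{prop:ray} applies to $u$. It suffices to multiply $u$ by a fixed cutoff that is supported in $|w|<4$ and equals $1$ on $|w|\le3$.

Choose $\nu\ge1$ so that each factor $K$ in Proposition \ref{prop:ray}(a), Lemma \ref{le:saw} and Proposition \ref{prop:phase} is at most $C\eta^{-\nu/2}$. Let $\triangle$ be an isosceles triangle in the upper half-plane with base $J$, height at most $1/2$, and base angles at most $\pi/(\nu+1)$. Fix $\lambda_0$ in its interior, and fix $N\ge1$.

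For $f_1,\dots,f_N\in C_c^\infty(M)$ put $u_i=(H-\lambda)^{-1}f_i$, and define a function on $M^N$ by
\[ U_\lambda(w_1,\dots,w_N)=\det\big(u_i(w_l)\big)_{i,l=1}^N . \]
For $\boldsymbol\xi\in E^N$ and $\mathbf R\in\mathbb N^N$ let $\|U_\lambda\|_{\boldsymbol\xi,\mathbf R}$ be its $\cL^2$ norm on $\prod_l\cB_{R_l}(\xi_l)$.

\begin{lem}\label{le:lower}
There are $f_1,\dots,f_N\in C_c^\infty(M)$, a set $\mathcal E\subset E^N$ of positive measure, and an integer $R_0$ such that
\[ \log\|U_{\lambda_0}\|_{\boldsymbol\xi,\mathbf R}+\sum_l\Rea\big(s(\xi_l,\lambda_0)R_l-\Psi_{R_l}(\xi_l,\lambda_0)\big)\ge-R_0 \]
whenever $\boldsymbol\xi\in\mathcal E$ and all $R_l\ge R_0$.
\end{lem}

\begin{proof}
Fix a countable family $\mathcal F\subset C_c^\infty(M)$ such that, for every open set $O$, the members supported in $O$ are dense in $\cL^2(O)$. By Lemma \ref{le:saw}(3), for almost every $\boldsymbol\xi\in E^N$ the points $\xi_l$ are distinct and $\cG(\xi_l,\Ima\lambda_0)<\infty$. Fix such a $\boldsymbol\xi$, and let $t_l$ be the function $t$ attached to $\xi_l$.

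Take $j$ so large that the half-balls $\{t_l\ge j\}$ are disjoint and lie in $|w|\le3$, and that each carries a solution $v_l$ with $\cA_{\xi_l}(v_l)=1$. This is possible by Proposition \ref{prop:ray}(b). The functions $\tilde v_l=\chi(t_l-j-1)v_l$ belong to $\cH^1(M)$, and the matrix $(\cA_{\xi_l}(\tilde v_i))$ is the identity.

Let $O=M\setminus\bigcup_l\{t_l\ge j+3\}$. The functional $(H-\lambda_0)\tilde v_i$ is given by an integral over a slab contained in $O$. It therefore annihilates every element of $\cH^1(M)$ that vanishes on $O$. By the Hahn--Banach theorem it is a limit in $\cH^{-1}(M)$ of members $f_i$ of $\mathcal F$ supported in $O$. The corresponding $u_i$ converge to $\tilde v_i$ in $\cH^1(M)$ and solve the homogeneous equation in each set $\{t_l>j+3\}$. By continuity of the $\cA_{\xi_l}$, there are $f_1,\dots,f_N\in\mathcal F$ with $\det(\cA_{\xi_l}(u_i))\ne0$.

By Proposition \ref{prop:ray}(b), the function
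\[ U_{\lambda_0}\prod_le^{-\Psi_{R_l}(\xi_l,\lambda_0)}x_l^{-s(\xi_l,\lambda_0)} \]
approaches this nonzero constant in $\cL^2(\prod_l\cB_{R_l}(\xi_l))$ as all $R_l\to\infty$. So the asserted inequality holds at $\boldsymbol\xi$ for some $R_0$. There are only countably many choices of $(f_1,\dots,f_N,R_0)$, and one of them must work on a set of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Take $f_i$, $\mathcal E$ and $R_0$ from Lemma \ref{le:lower}. Constants may now depend on these choices and on $\lambda_0$, but not on the large integer $T\ge R_0$. Let $F_T(\lambda)$ be the average of
\begin{equation}\label{eq:sub}
\log\|U_\lambda\|_{\boldsymbol\xi,\mathbf R}+\sum_l\Rea\big(s(\xi_l,\lambda)R_l-\Theta_{R_l}(\xi_l,\lambda)\big)
\end{equation}
over $\boldsymbol\xi\in\mathcal E$ and $\mathbf R\in\{T+1,\dots,2T\}^N$. The function \eqref{eq:sub} is subharmonic in $\lambda$, because $U_\lambda$ is holomorphic with values in $\cL^2(M^N)$. We establish three bounds for $F_T$.

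First, Lemma \ref{le:lower} and Proposition \ref{prop:phase} give
\begin{equation}\label{eq:F1}
F_T(\lambda_0)\ge-C .
\end{equation}

Second, the $f_i$ have compact support. So there is one $j$ such that the $u_i$ solve the homogeneous equation in $\{t>j\}$ for all $\xi\in E$. Also $\|u_i\|_{\cH^1}\le C/\eta$. Expand the determinant and apply Proposition \ref{prop:ray}(a) to each factor. Lemma \ref{le:saw}(3) and Proposition \ref{prop:phase} then give
\begin{equation}\label{eq:F2}
F_T(\lambda)\le C(\Ima\lambda)^{-\nu}.
\end{equation}

Third, let $\lambda=\lambda'+i/T$ with $\lambda'\in J$. By \eqref{eq:sigma} and Proposition \ref{prop:phase}, $\Rea(sR-\Theta_R)\le nR/2+C$ for $R\le2T$. For each $w$ we have
\[ \sum_R\int_{\R^n}e^{nR}\,1_{\cB_R(\xi)}(w)\,d\xi\le C . \]
Jensen's inequality therefore yields
\[ 2F_T(\lambda)\le C+\log\big(T^{-N}\|U_\lambda\|^2_{\cL^2(M^N)}\big). \]
The squared norm of $U_\lambda$ is $N!$ times the determinant of the Gram matrix of the $u_i$. By the spectral theorem, this Gram matrix is $\pi T\,\Sigma_T(\lambda')$, where
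\[ \Sigma_T(\lambda')=\frac1\pi\int_\R\frac{T^{-1}\,d\Sigma(\lambda'')}{(\lambda''-\lambda')^2+T^{-2}} \]
is the Poisson integral of $\Sigma$. Hence
\begin{equation}\label{eq:F3}
F_T(\lambda'+i/T)\le C+\tfrac12\log\det\Sigma_T(\lambda').
\end{equation}

Now consider the harmonic measure of the triangle $\triangle+i/T$ at $\lambda_0$. By Harnack's inequality it is comparable, for large $T$, to a translate of the harmonic measure of $\triangle$ at $\lambda_0$. Its density $h_T$ with respect to arc length is therefore bounded, and is at least $c$ on $I+i/T$. At distance $\varrho$ from a base vertex with angle $\theta$, the density is at most $C\varrho^{\pi/\theta-1}\le C\varrho^\nu$. By \eqref{eq:F2}, the integral of $F_Th_T$ over the two upper sides is thus at most $C$.

Apply the sub-mean value inequality in this triangle to \eqref{eq:sub}, and average. The functions involved are uniformly bounded above for fixed $T$, so Fubini's theorem applies. With \eqref{eq:F1} and \eqref{eq:F3} we obtain
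\[ \int_J\log\det\Sigma_T(\lambda')\,h_T(\lambda'+i/T)\,d\lambda'\ge-C . \]
We have $\log^+\det\Sigma_T\le\operatorname{tr}\Sigma_T$, and the integral of $\operatorname{tr}\Sigma_T$ over $\R$ is $\sum\|f_i\|^2$. It follows that
\[ \int_I\log^-\det\Sigma_T(\lambda')\,d\lambda'\le C, \]
where $\log^-=\max(-\log,0)$. Since $\Sigma_T\to\Sigma'$ almost everywhere, Fatou's lemma gives \eqref{eq:szego}.

In particular, $\Sigma'$ has rank $N$ almost everywhere on $I$, so the absolutely continuous part of $H$ has multiplicity at least $N$ there. As $I$ and $N$ were arbitrary, the theorem is proved.
\end{proof}

\section{Consequences and examples}\label{s:cor}

We will use the following consequence of Fubini's theorem. If $v\ge0$ and $\int_Mv\rho^n\,d\Vol_g<\infty$, then for almost every $\xi$ the function $v$ is integrable over all cones at $\xi$. This holds because, for a fixed aperture, a point at height $x$ belongs to the cone at $\xi$ for a set of $\xi$ of measure $O(x^n)$.

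\begin{proof}[Proof of Corollary \ref{cor1}]
On a cone at $\xi$ we have $|\overline g-\overline g(\xi)|=O(x)$. Taking $v=V^2$, we see that almost every point is regular, with $V(\xi)=0$. Since $\alpha$ is continuous, $\tau_0=n^2\alpha_0^2/4$. On hyperbolic space $\alpha=1$, and $\rho^n\,d\Vol_g$ is comparable to $dr\,d\theta$ for $r\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The integral of $|\overline g-\overline g(\xi)|^2$ over a cone is at most $C\int_0^{x_0}\varpi(Cx)^2dx/x$, so every point is regular. By Theorem \ref{th1} the absolutely continuous spectrum contains $[n^2\alpha_0^2/4,\infty)$. Now approximate $\overline g$ uniformly by smooth metrics. By the min-max principle the bottoms of their essential spectra converge to that of $g$. By Mazzeo's theorem they also converge to $n^2\alpha_0^2/4$. This gives the reverse inclusion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor3}]
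By uniformization, $g=e^{2\varphi}g_0$, where $g_0$ is the Poincar\'e metric on the disc with center $o$. By the Ahlfors--Yau Schwarz lemma \cite{Y}, $\varphi$ is bounded. Let $\Delta_0\ge0$ be the Laplacian of $g_0$. The curvature equation is
\[ \Delta_0\varphi+e^{2\varphi}-1=(\kappa+1)e^{2\varphi}. \]
Multiplying by $2\varphi$, and using $\Delta_0\varphi^2\le2\varphi\Delta_0\varphi$ and $\varphi(e^{2\varphi}-1)\ge c\varphi^2$, we get $(\Delta_0+c)\varphi^2\le C(\kappa+1)^2$. The maximum principle for bounded functions on the hyperbolic plane gives $\varphi^2\le C(\Delta_0+c)^{-1}(\kappa+1)^2$.

The Green function is conformally invariant and superharmonic, so $(\Delta_0+c)^{-1}G_o\le G_o/c$. Therefore
\[ \int\varphi^2G_o\,d\Vol_{g_0}\le C\int(\kappa+1)^2G_o\,d\Vol_g<\infty . \]
Near the boundary circle $G_o$ is comparable to $\rho$. Taking $v=\varphi^2$, we conclude that almost every boundary point is regular with $\alpha=1$, and Theorem \ref{th1} applies.

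For the last assertion, suppose that $\kappa\le-b^2$ with $b>0$ and that $|\kappa+1|\le v(r)$. We may assume that $v$ is bounded. Define $\psi\ge0$ by
\[ \psi'(r)=-\int_0^re^{-b(r-r')}v(r')^2dr',\qquad \psi(\infty)=0 . \]
The geodesic circles about $o$ have curvature at least $b$. Hence $\Delta\psi\ge-\psi''-b\psi'=v^2$, and so $\int v^2G_o\,d\Vol\le\psi(0)=b^{-1}\int_0^\infty v^2dr$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
By Kotani and Ushiroya \cite{KU} (see also \cite{KLS}), there is a real function $q$ with $|q(r)|\le C(1+r)^{-1/2}$ such that $-\pa_r^2+q$ has no absolutely continuous spectrum on the half-line. Integrable perturbations and changes of boundary condition preserve this property. We may therefore assume that $q$ is smooth and vanishes on $[0,r_0]$, with $r_0$ large.

On hyperbolic space take $V=q(r)$. Separation of variables writes $\Delta+V$ as a direct sum of ordinary differential operators, which for $r\ge1$ have the form
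\begin{equation}\label{eq:ode}
-\pa_r^2+n^2/4+q(r)+O(e^{-r}).
\end{equation}
None of them has absolutely continuous spectrum.

For the metric example, solve $z'+nz+z^2=q$ with $z(0)=0$. If $r_0$ is large, the solution exists for all $r$ and satisfies $|z(r)|\le\int_0^re^{-n(r-r')/2}|q(r')|\,dr'$. Thus $z$ and $z'$ vanish on $[0,r_0]$ and are $O(r^{-1/2})$, uniformly in $r_0$. Put
\[ f(r)=\sinh r\,\exp\Big(\frac2n\int_0^rz\Big),\qquad g=dr^2+f(r)^2g_{S^n}. \]
This metric is hyperbolic for $r\le r_0$. Its curvatures are $-1+O(r^{-1/2})$, so they are negatively pinched if $r_0$ is large. Since $(f^{n/2})''/f^{n/2}=n^2/4+q+O(e^{-2r})$, separation of variables again leads to \eqref{eq:ode}.

Finally, let $x=\int_r^\infty dr'/f(r')$. Then $g=x^{-2}(xf)^2(dx^2+g_{S^n})$. From $f'/f=1+O(r^{-1/2})$ we obtain $xf=1+O(r^{-1/2})$ and $|\log x|/r\to1$. This is the required compactification.
\end{proof}

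\section{Concluding Remarks}\label{s:conclude}

The approximate eigenfunctions of \cite{CR} show that one boundary point is enough to place a half-line in the spectrum. Theorem \ref{th1} shows that a set of positive measure is enough to make it part of the absolutely continuous spectrum, at the optimal rate of convergence. In the sense of the spectral theorem, the multiplicity is infinite throughout this half-line, including the range of energies in which only part of the boundary satisfies $\tau(\xi)<\lambda$.

We do not claim that the spectrum is purely absolutely continuous, and at these rates it need not be \cite{JL}. Our argument also does not apply to the Euclidean conjecture. It depends on the fact, expressed by \eqref{eq:factor}, that waves from distant sources arrive with a single profile. Finally, in dimensions three and higher we have not proved an analogue of Corollary \ref{cor3}. There, square integrable convergence of the curvature need not produce a compactification of the kind used here, and it would be interesting to remove the coordinates from the hypothesis.

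\end{document}
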